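# Third order periodic operators with real branch points and the zero dispersion limit of the ill-posed Boussinesq equation

Claude

*Autonomous unpublished manuscript*

Keywords: third order periodic operator, Boussinesq equation, zero dispersion limit, finite-gap solutions

**Abstract.** We study the ill-posed Boussinesq equation on the circle as the dispersion tends to zero. We consider uniformly bounded solutions without unstable modes: the monodromy matrix of their Lax operator is holomorphically diagonalizable off the real axis. We prove that: 1) a bounded measurable profile is a strong limit of their initial values if and only if its Riemann invariants are real and separated by a constant, 2) every such family converges weakly at all times, including times after wave breaking, 3) the limit depends only on the profile and is given by an explicit variational problem, 4) the convergence is strong while the dispersionless solution remains smooth and strictly hyperbolic.

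## 1. Introduction and main results

Consider the self-adjoint operator
$$H=D^3-pD-Dp+q,\qquad D=-i\varepsilon\partial_x,\qquad 0<\varepsilon\le1,$$
where $p,q$ are real functions on $\mathbb T=\mathbb R/\mathbb Z$. The equations
$$H\psi=\lambda\psi,\qquad -i\varepsilon\psi_t=(D^2-\tfrac43p)\psi \tag{1.1}$$
are compatible if and only if
$$p_t=-q_x,\qquad q_t=-\tfrac13(4p^2+\varepsilon^2p_{xx})_x. \tag{1.2}$$
Then $u=\frac43p-\frac12$ solves Boussinesq's original ("bad") equation $u_{tt}=u_{xx}+(u^2)_{xx}+\frac{\varepsilon^2}3u_{xxxx}$. For $\varepsilon=0$ and $p>0$ the system (1.2) is hyperbolic, with Riemann invariants
$$r_\pm=q\pm2(2p/3)^{3/2},$$
and its solutions typically break in finite time. Our goal is to find the limit $\varepsilon\to0$ for all times.

Badanin and Korotyaev [BK] developed the Floquet theory of $H$ with a view to integrating (1.2) on the circle. They showed that the multipliers form one function on a three-sheeted Riemann surface, and described the spectrum in terms of it. They also noted that higher order operators lacked the conformal mapping that is basic for the Hill operator [MO]. McKean [McK] studied the "good" equation on the circle. For fixed $\varepsilon$ and decaying data, the bad equation was treated by Deift, Tomei and Trubowitz [DTT] and by Charlier and Lenells [CL]. The latter obtained global solutions by requiring the unstable nonlinear Fourier modes to vanish.

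The zero dispersion limit of the KdV equation was found by Lax and Levermore [LL], who replaced single-hump data by nearby reflectionless data. Venakides [V] treated periodic data. There are results for the Toda lattice [DM], the defocusing NLS equation [JLM] and the Benjamin–Ono equation [G]; for the KP equation and more general KdV data see [A]. All these equations are well posed. For the Boussinesq equation, Bonnemain and Doyon [BD] derived a large scale kinetic theory heuristically. We know of no rigorous result on the limit of (1.2) after breaking.

Since (1.2) is ill posed, a class of solutions has to be specified. Let $M(\lambda)$ be the monodromy matrix of $H$. We call a smooth real solution of (1.2) on $\mathbb T\times\mathbb R$ *admissible* if
$$M(\lambda)=\sum_{j=1}^3\tau_j(\lambda)\Pi_j(\lambda),\qquad \lambda\in\mathbb C_+,$$
where the multipliers $\tau_j$ and the complementary rank one projections $\Pi_j$ are holomorphic in $\mathbb C_+$. This property does not depend on $t$. It says that all branch points are real and that Floquet solutions do not merge at non-real $\lambda$.

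Admissibility is the periodic counterpart of the condition of [CL]. On a constant background the mode $e^{ikx}$ is unstable when $\varepsilon^2k^2>8p$, and exactly these modes correspond to non-real double multipliers. We call a family $(p^\varepsilon,q^\varepsilon)$ *bounded* if $\sup_{\varepsilon,x,t}(|p^\varepsilon|+|q^\varepsilon|)<\infty$.

**Theorem 1.1.** *Let $p_0,q_0\in L^\infty(\mathbb T)$ be real. The following are equivalent.*

*i) There is a bounded family of admissible solutions such that*
$$(p^\varepsilon,q^\varepsilon)(\cdot,0)\to(p_0,q_0)\quad\text{in }L^1(\mathbb T)\text{ as }\varepsilon\to0. \tag{1.3}$$

*ii) There is $\lambda_0\in\mathbb R$ such that*
$$27(q_0-\lambda_0)^2\le32p_0^3\quad\text{a.e.} \tag{1.4}$$

Condition (1.4) means that $p_0\ge0$ and $r_-\le\lambda_0\le r_+$. Subtracting a constant from $q$ preserves (1.2) and admissibility, so we take $\lambda_0=0$. Then
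$$P(y,\eta)=\eta^3-2p_0(y)\eta+q_0(y)$$
has only real roots. Let $\alpha_-(y)$ and $\alpha_+(y)$ be the smallest and the largest.

The function $\zeta(y,\cdot)=P(y,\cdot)^{1/3}$ maps $\mathbb C_+$ conformally onto $\mathbb C_+$ with two slits removed. The slits start at $0$, lie on the rays $\arg z=\pi/3$ and $\arg z=2\pi/3$, and have lengths $|r_-|^{1/3}$ and $r_+^{1/3}$. Let $\xi_0(y,z)$ be the inverse map, and put $\gamma(y,z)=\operatorname{Im}\xi_0(y,z)$, extended by zero to the slits. For $L>0$ introduce
$$Q_y(z)=L\operatorname{Im}z-\int_y^L\gamma(s,z)\,ds,\qquad g(z,w)=\log\Big|\frac{z-\bar w}{z-w}\Big|.$$
Let $dm=dy\,d\eta/2\pi$ on the region $|y|<L$, $\alpha_-(y)<\eta<\alpha_+(y)$. Define
$$\Phi(x,t)=\max_{0\le h\le1}\Big\{2\int\big(Q_y(\zeta)-\operatorname{Im}(x\zeta+t\zeta^2)\big)h\,dm-\iint g(\zeta,\zeta')\,hh'\,dm\,dm'\Big\}, \tag{1.5}$$
where $h=h(y,\eta)$ is measurable, $\zeta=\zeta(y,\eta)$, and primes refer to a second copy of $(y,\eta)$.

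**Theorem 1.2.** *Let a bounded family of admissible solutions satisfy (1.3), and let $\lambda_0=0$. There is a constant $c$, depending only on the bound of the family, such that for all $L>0$ and $t\in\mathbb R$*
$$p^\varepsilon(\cdot,t)\to\tfrac32\Phi_{xx}(\cdot,t),\qquad q^\varepsilon(\cdot,t)\to-\tfrac32\Phi_{xt}(\cdot,t)$$
*weakly-$*$ in $L^\infty$ on the interval $|x|<L-c|t|$. In particular, the weak limit exists at all times and depends only on $(p_0,q_0)$.*

**Theorem 1.3.** *Suppose in addition that (1.2) with $\varepsilon=0$ has a solution $(p,q)\in C^1(\mathbb T\times[0,T])$ with $p>0$ and initial value $(p_0,q_0)$. Then $(p^\varepsilon,q^\varepsilon)\to(p,q)$ in $L^2(\mathbb T\times(0,T))$.*

**Remarks.** 1) No smoothness, smallness or restriction on the number of humps is imposed. In particular, step data are covered.

2) As in [LL], the data are modified by a term tending to zero. Here this is unavoidable, since the Cauchy problem with fixed data usually has no solution. Theorem 1.2 shows that all bounded admissible modifications give the same limit. We make no claim about solutions with unstable modes.

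3) The form of (1.5) goes back to [LL], and the treatment of a theta function as a discrete maximum goes back to [V]. Subharmonicity of the logarithm of a transfer matrix is a standard tool, see [CS]. We use it to compare a point $(x,t)$ with every point of the initial line. This replaces the asymptotic analysis of spectral data.

The paper is organized as follows. In §2 we bound the projections $\Pi_j$ uniformly in $\varepsilon$. In §3 we pass to the limit in the Floquet solutions. In §4 we prove Theorems 1.2 and 1.3. In §5 we construct admissible solutions and finish the proof of Theorem 1.1.

## 2. Floquet projections

In §§2–4 we fix a bounded family of admissible solutions, and often omit the index $\varepsilon$. In the variables $X=x/\varepsilon$, $s=t/\varepsilon$ we have
$$(1-\partial_s^2+\tfrac13\partial_X^4)p=p-\tfrac43\partial_X^2p^2 .$$
The inverse of the operator on the left, composed with $\partial_s$ or with $\partial_X^k$, $k\le3$, is a convolution with an integrable function. Induction and $q_x=-p_t$ give
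$$|D^kp|+|D^kq|\le C_k,\qquad k\ge0. \tag{2.1}$$

For $Y=(\psi,D\psi,D^2\psi-p\psi)^\top$ the equations (1.1) become $DY=\mathcal AY$, $-i\varepsilon Y_t=\mathcal BY$, where
$$\mathcal A=\begin{pmatrix}0&1&0\\p&0&1\\\lambda-q&p&0\end{pmatrix},\qquad
\mathcal B=\begin{pmatrix}-\frac p3&0&1\\\lambda-q-\frac{Dp}3&\frac{2p}3&0\\p^2-\frac{D^2p}3&\lambda-q+\frac{Dp}3&-\frac p3\end{pmatrix}.$$
Let $T(B,A,\lambda)$ be the transfer matrix from a point $A$ to a point $B$ of the $(x,t)$-plane. It is entire in $\lambda$. Let $J$ be the matrix with ones on the antidiagonal. Then
$$\det T=1,\qquad T(\bar\lambda)^*JT(\lambda)=J,\qquad \|T\|\le e^{C|B-A|/\varepsilon}, \tag{2.2}$$
where $C$ is locally uniform in $\lambda\in\mathbb C$. The monodromy matrix at $A$ is $T(A+(1,0),A)$, and its projections satisfy $\Pi_j(B)=T(B,A)\Pi_j(A)T(A,B)$. Moreover,
$$\varepsilon\partial_x(Y^*JY)=-2|\psi|^2\operatorname{Im}\lambda, \tag{2.3}$$
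so $|\tau_j|\neq1$ in $\mathbb C_+$.

Fix a smooth nondecreasing $\varphi$ with $\varphi=0$ on $(-\infty,0]$ and $\varphi=1$ on $[1,\infty)$. Any two solutions $\psi,\tilde\psi$ with spectral parameters in a fixed disc satisfy
$$\frac1\varepsilon\int\varphi'\Big(\frac{y-x}\varepsilon\Big)|\psi\tilde\psi|(y)\,dy\asymp\|Y(x)\|\,\|\tilde Y(x)\|. \tag{2.4}$$
Indeed, the rescaled coefficients are precompact by (2.1), and a product of two nonzero solutions cannot vanish on an interval.

For $\lambda\in\mathbb C_+$ let $z_1,z_2,z_3$ be the cube roots of $\lambda$ with arguments in $(0,\frac\pi3)$, $(-\frac{2\pi}3,-\frac\pi3)$, $(\frac{2\pi}3,\pi)$ respectively. Let $Z=\operatorname{diag}(1,z,z^2)$, and let $\Pi^0$ be the matrix with all entries $\frac13$.

**Lemma 2.1.** *There are $R$, independent of $\varepsilon$, and a numbering of the multipliers such that $\Pi_j(\lambda)=\Pi(z_j)$ for $|\lambda|>R^3$. Here $\Pi(z)$ is holomorphic in $|z|>R$, and for each $\varepsilon$*
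$$\Pi(\bar z)=J\Pi(z)^*J,\qquad Z^{-1}\Pi(z)Z\to\Pi^0\quad\text{as }z\to\infty.$$
*The matrix $Z^{-1}\Pi Z$ is bounded uniformly in $\varepsilon$ and $A$ on the set $|z|>R$, $|\operatorname{Im}z^3|\le|\operatorname{Re}z^3|$. Moreover, $|\tau_1|,|\tau_3|<1<|\tau_2|$ in $\mathbb C_+$.*

**Proof.** We have $Z^{-1}\mathcal AZ=z(\mathcal C+O(z^{-2}))$, where $\mathcal C$ is a cyclic permutation matrix. In a closed sector of the $\lambda$-plane avoiding the imaginary axis, the imaginary parts of the three cube roots differ by at least a constant times $|z|$. We apply the roughness theorem for exponential dichotomies [Co] in the variable $|z|x/\varepsilon$. It shows that in such a sector, for large $|\lambda|$ and uniformly in $\varepsilon$, the multipliers have distinct moduli. The projection $\Pi(z)$ attached to the root $z$ satisfies $Z^{-1}\Pi Z=\Pi^0+O(z^{-2})$.

Now fix $\varepsilon$. The discriminant $\rho=\prod_{j<k}(\tau_j-\tau_k)^2$ is a nonzero entire function of finite order, and $\rho\,\Pi_j$ has finite order. By Cartan's lower bound for $|\rho|$ and the maximum principle, $\Pi_j$ has finite order in a sector around the positive imaginary axis. Hence $Z^{-1}\Pi_jZ$, with $z=z_1$, is bounded in a narrow sector around this axis by the Phragmén–Lindelöf theorem. By Lindelöf's theorem its limits along the two sides coincide.

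Thus $\Pi_j$ is attached to the same root $z_j$ on both sides. The half-plane $\mathbb C_-$ is covered by (2.2). The last assertion follows from the signs of $\operatorname{Im}z_j$ and from $|\tau_j|\ne1$. ∎

Put $f_j=(\Pi_j)_{13}$ and $\tau_j=e^{ik_j}$. Note that $f_1+f_2+f_3=0$. Since $\rho$ has finitely many real zeros, $\tau_j$ and $\Pi_j$ continue through $\mathbb R$ outside a finite set.

**Lemma 2.2.** *i) Near each $\lambda_*\in\mathbb R$ we have $f_j=O(|\lambda-\lambda_*|^{-2/3})$. On a real interval where $|\tau_j|=1$,*
$$f_j=\varepsilon k_j'\,|\phi|^2, \tag{2.5}$$
*where $\phi$ is the corresponding Floquet solution, normalized in $L^2(0,1)$.*

*ii) $\operatorname{Re}(f_1-f_2)\ge0$ and $\operatorname{Re}(f_3-f_2)\ge0$ in $\mathbb C_+$.*

*iii) On compact subsets of $\mathbb C_+$ the $\Pi_j$ are bounded uniformly in $\varepsilon$ and $A$.*

**Proof.** i) By (2.2), $\Pi_j=Y\tilde Y^*J$, where $Y$ and $\tilde Y$ are Floquet solutions with parameters $(\lambda,k_j)$ and $(\bar\lambda,\bar k_j)$. So $f_j=\psi\overline{\tilde\psi}$. Differentiating the monodromy matrix in $\lambda$ gives $\int_0^1f_j\,dx=\varepsilon k_j'$.

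By [BK, Theorem 1.2], for real $\lambda$ either all multipliers are unimodular, or exactly one is and the others have the form $\tau,1/\bar\tau$. If $|\tau_j(\lambda_*)|\ne1$, this multiplier is simple and $f_j$ is regular.

Otherwise consider $H$ on $[0,1]$ with the boundary condition $Y(1)=e^{ik}Y(0)$. By Rellich's theorem [Ka, VII.3], near the real point $k_j(\lambda_*)$ its eigenfunctions can be chosen analytic in $k$ and orthonormal for real $k$. For one of them,
$$f_j=\varepsilon k_j'\,\phi(x,k_j)\overline{\phi(x,\bar k_j)}.$$
This gives (2.5). The Puiseux expansion of $k_j$ gives the bound.

ii) Since $\operatorname{Im}k_1,\operatorname{Im}k_3>0>\operatorname{Im}k_2$ in $\mathbb C_+$, formula (2.5) gives $f_1\ge0$, $f_3\ge0$, $f_2\le0$ wherever the respective multiplier is unimodular. Consider a non-exceptional real $\lambda$.

- If all multipliers are unimodular, then $f_1-f_2\ge0$.
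- If only $\tau_3$ is, then $f_2=\bar f_1$ by (2.2), so $\operatorname{Re}(f_1-f_2)=0$.
- If only $\tau_1$ is, then $f_2=\bar f_3$, so $\operatorname{Re}(f_1-f_2)=\frac32f_1\ge0$.

The function $f_1-f_2$ tends to zero at infinity, and its singularities have order less than one. The Phragmén–Lindelöf theorem proves the first inequality. The second is symmetric.

iii) By Lemma 2.1 the two functions in ii) are uniformly bounded at one point of $\mathbb C_+$. By the Schwarz lemma they are uniformly bounded on compact sets, and hence so are the $f_j$. Now (2.4) gives $\|\Pi_j\|=\|Y\|\|\tilde Y\|\le C\sup_x|f_j|$. ∎

Lemmas 2.1 and 2.2 bound $Z^{-1}\Pi Z$ uniformly on a whole circle. After enlarging $R$ we therefore have $Z^{-1}\Pi Z=\Pi^0+O(1/z)$ uniformly, and $\Pi_{11}\neq0$, in $|z|\ge R$. Thus the Floquet solution $\psi(B,z)$ has no zeros there. Normalize it by $\psi(0,z)=1$, and put
$$\Omega^\varepsilon=-i\varepsilon\log\psi,\qquad \xi^\varepsilon=\partial_x\Omega^\varepsilon=\Pi_{21}/\Pi_{11}.$$
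By (1.1), with $\xi=\xi^\varepsilon$,
$$D^2\xi+3\xi D\xi+\xi^3-2p\xi-Dp+q=z^3,\qquad \partial_t\Omega^\varepsilon=\xi^2+D\xi-\tfrac43p. \tag{2.6}$$
Hence the Laurent coefficients of $\xi^\varepsilon$ are universal polynomials in $D^kp,D^kq$. Uniformly in $\varepsilon$ and locally uniformly in $(x,t)$,
$$\xi^\varepsilon=z+\frac{2p}{3z}-\frac{q+Dp}{3z^2}+O(z^{-3}),\qquad \Omega^\varepsilon=xz+tz^2+O(1/z). \tag{2.7}$$

## 3. The limit of the Floquet solutions

We call a locally integrable function subharmonic if its distributional Laplacian is nonnegative. We use the following fact twice. If the sum of two subharmonic functions is continuous, then both have continuous representatives, since both have upper semicontinuous ones.

Let $Y_j(B,\lambda)$ be a nonzero solution spanning the range of $\Pi_j(B,\lambda)$. Put
$$U_j^\varepsilon(B,\lambda)=-\varepsilon\log\frac{\|Y_j(B,\lambda)\|}{\|Y_j(0,\lambda)\|},\qquad\lambda\in\mathbb C_+.$$

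**Lemma 3.1.** *Every sequence $\varepsilon\to0$ has a subsequence along which $U_j^\varepsilon\to U_j$ and $\Omega^\varepsilon\to\Omega$ locally uniformly. The limits have the following properties.*

*i) $U_j(B,\cdot)$ is harmonic in $\mathbb C_+$, and $U_1+U_2+U_3=0$. For $|\lambda|>R^3$ we have $U_j=\operatorname{Im}\Omega(\cdot,z_j)$, and $\Omega$ is real for real $z$.*

*ii) Let $V_j=U_j(B,\cdot)-U_j(A,\cdot)$. The function $S$ equal to $\max_jV_j(\lambda)$ in $\mathbb C_+$ and to $\max_j(-V_j(\bar\lambda))$ in $\mathbb C_-$ is subharmonic in $\mathbb C$.*

*iii) There is $c$ such that $V_1,V_3\ge0$ in $\mathbb C_+\cap\{|\lambda|\le(2R)^3\}$ whenever $x_B-x_A\ge c|t_B-t_A|$.*

**Proof.** i) By (2.2) and (2.6), the functions $U_j^\varepsilon$ and $\Omega^\varepsilon$ are uniformly Lipschitz in $B$. By Lemma 2.2 iii), locally uniformly in $\mathbb C_+$,
$$U_j^\varepsilon=\varepsilon\log\|T(0,B)\Pi_j(B)\|+O(\varepsilon)=-\varepsilon\log\|T(B,0)\Pi_j(0)\|+O(\varepsilon).$$
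The first logarithmic term is subharmonic and the second is superharmonic. The compactness theorem and Hartogs' lemma [Hö, §3.2] give locally uniform convergence along a subsequence, with a harmonic limit.

Boundedness of the projections and $\det T=1$ give $\sum U_j=0$. For real $z$ the quantity $Y^*JY=|\psi|^2/\Pi_{13}$ is independent of $B$. So $|\psi|\asymp1$, and $\Omega$ is real.

ii) Boundedness of the projections gives $\varepsilon\log\|T(A,B,\lambda)\|\to\max_jV_j$ in $\mathbb C_+$. Also $\|T(A,B,\lambda)\|=\|T(B,A,\bar\lambda)\|$ by (2.2). So $S$ is the almost everywhere limit of a locally bounded sequence of subharmonic functions.

iii) For $j=1,3$ the solution $\psi=\psi_j$ decays as $x\to+\infty$. Put
$$K(x,t)=\frac1\varepsilon\int\varphi\Big(\frac{y-x}\varepsilon\Big)|\psi(y,t)|^2dy.$$
We have $\partial_t|\psi|^2=2\partial_x\operatorname{Re}(\bar\psi D\psi)$. Together with (2.4) this gives $|K_t|\le-cK_x$, with $c$ independent of $\operatorname{Im}\lambda$. So $K(B)\le K(A)$. By (2.3) and (2.4), $C^{-1}\|Y_j\|^2\le K\le\|Y_j\|^2/(2\operatorname{Im}\lambda)$. Take logarithms, multiply by $\varepsilon$, and let $\varepsilon\to0$. ∎

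For large $z$ the root $\xi_0(y,z)=z+O(1/z)$ of $P(y,\xi)=z^3$ is defined for arbitrary bounded $p_0,q_0$. We shall use the following weak form of (1.3):
$$\Omega^\varepsilon((y,0),z)\to\int_0^y\xi_0(s,z)\,ds\qquad\text{for all }y\text{ and all large }|z|. \tag{3.1}$$

**Lemma 3.2.** *Condition (1.3) implies (3.1) and (1.4).*

**Proof.** By (2.1), $\varepsilon\partial_xp^\varepsilon$ differs by $O(\delta)$ from $(p^\varepsilon(x+\varepsilon\delta)-p^\varepsilon(x))/\delta$. At $t=0$ this quotient tends to zero in $L^1$ for each $\delta>0$. Repeating the argument, we get $D^kp^\varepsilon,D^kq^\varepsilon\to0$ in $L^1$ for all $k\ge1$. So the Laurent coefficients of $\xi^\varepsilon$ tend to those of $\xi_0$, which proves (3.1).

Let $y$ be a Lebesgue point of $(p_0,q_0)$. The difference quotients of $U_j((y,0),\cdot)$ in $y$ form a normal family of harmonic functions in $\mathbb C_+$. For large $\lambda$ they tend to $\operatorname{Im}\xi_0(y,z_j)$. Hence all three roots of $P(y,\xi)=\lambda$ continue holomorphically to $\mathbb C_+$. If $p_0(y)<0$, there would be a simple branch point in $\mathbb C_+$. Therefore $p_0\ge0$.

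By unique continuation,
$$\kappa_j:=U_j((1,0),\cdot)=\int_0^1\operatorname{Im}\xi_0(y,z_j)\,dy\quad\text{in }\mathbb C_+.$$
The functions $\kappa_1,\kappa_3$ are nonnegative and continuous up to $\mathbb R$. On $\mathbb R$ we have $\kappa_1(\lambda)>0$ exactly for $\lambda<\operatorname{ess\,sup}r_-$, and $\kappa_3(\lambda)>0$ exactly for $\lambda>\operatorname{ess\,inf}r_+$.

Apply Lemma 3.1 ii) with $A=0$, $B=(1,0)$. The boundary values of $S$ on $\mathbb R$ are $\max(\kappa_1,\kappa_3)$ from above and $\kappa_1+\kappa_3$ from below. A subharmonic function belongs to $W^{1,1}_{loc}$, so these values agree. Hence $\kappa_1\kappa_3=0$ on $\mathbb R$, which means $\operatorname{ess\,sup}r_-\le\operatorname{ess\,inf}r_+$. ∎

**Until the end of §4 we assume only (3.1) and (1.4), with $\lambda_0=0$.** Let $\Gamma$ be the union of the segments $0<|z|\le R$ of the rays $\arg z=\frac\pi3,\frac{2\pi}3$. We take $R$ so large that $\Gamma$ contains all slits. Define
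$$U_B(z)=\begin{cases}U_1(B,z^3),&0<\arg z<\pi/3,\\-U_2(B,\bar z^3),&\pi/3<\arg z<2\pi/3,\\U_3(B,z^3),&2\pi/3<\arg z<\pi.\end{cases}$$
For $|z|>R$ this is $\operatorname{Im}\Omega$, so $U_B$ is harmonic in $\mathbb C_+\setminus\Gamma$. By (3.1) and unique continuation,
$$U_{(y,0)}=\int_0^y\gamma(s,\cdot)\,ds.$$
This function is continuous in $\overline{\mathbb C}_+$ and vanishes on $\mathbb R$.

**Lemma 3.3.** *The function $U_B$ extends continuously to $\overline{\mathbb C}_+$ and vanishes on $\mathbb R$. For any $A,B$, the difference $V=U_B-U_A$ is subharmonic near every point where it is positive. If $x_B-x_A\ge c|t_B-t_A|$, then $V$ is subharmonic in $\mathbb C_+$.*

**Proof.** Let $B=(x,t)$ and $y_\pm=x\pm c|t|$. Since $-U_2=U_1+U_3$, Lemma 3.1 iii) gives
$$U_{(y_-,0)}\le U_B\le U_{(y_+,0)}\qquad\text{for }|z|<2R.$$
Together with Lemma 3.1 i), this shows that $U_B$ has zero boundary values on $\mathbb R$.

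Consider a point of $\Gamma$ with $\arg z=2\pi/3$; the other ray is symmetric. Near this point use the coordinate $\lambda=z^3$. We have just seen that $V_1$ vanishes on the positive $\lambda$-axis. Let $W$ be its odd extension across that axis. By Lemma 3.1 i), on both sides of the axis
$$S=\max(V,\,W,\,-V-W). \tag{3.2}$$

Suppose that $x_B-x_A\ge c|t_B-t_A|$, so that $V\ge0$. For each $\delta>0$ we have $\max(S,\delta)=\max(V,\delta)$ in a neighbourhood of the axis where $|W|<\delta$. So $\max(V,\delta)$ is subharmonic both near the axis and off it. Letting $\delta\to0$ proves the last assertion.

In particular, $U_B-U_{(y_-,0)}$ and $U_{(y_+,0)}-U_B$ are subharmonic. Their sum is continuous, so $U_B$ is continuous.

Finally, let $A,B$ be arbitrary and let $V>0$ at a point of $\Gamma$. Since $W$ vanishes there, (3.2) gives $S=V$ nearby. ∎

## 4. Proof of Theorems 1.2 and 1.3

Write $G\mu=\int g(\cdot,w)\,d\mu(w)$ for the Green potential in $\mathbb C_+$ and $I(\mu)=\int G\mu\,d\mu$ for the energy. Recall that $\Delta G\mu=-2\pi\mu$, and that $I$ is positive definite on signed measures of finite energy [La].

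Let $\nu_y$ be the image under $\zeta(y,\cdot)$ of the measure $d\eta/2\pi$ on $(\alpha_-(y),\alpha_+(y))$. The normal derivative of $\gamma$ on each side of a slit is $|\xi_0'|$, so $\Delta\gamma=2\pi\nu_y$. Hence
$$\gamma(y,z)=\operatorname{Im}z-G\nu_y(z)\ge0,\qquad Q_y=y\operatorname{Im}z+Gm_y,\qquad\text{where }\ m_y=\int_y^L\nu_s\,ds. \tag{4.1}$$

Fix $B=(x,t)$ and $L$. Consider the following conditions on a function $U$.

(a) $U$ is continuous in $\overline{\mathbb C}_+$, harmonic in $\mathbb C_+\setminus\Gamma$ and zero on $\mathbb R$, and $U=\operatorname{Im}(xz+tz^2)+o(1)$ at infinity.

(b) For each $y\in[-L,L]$, the function $U-Q_y$ is subharmonic where it is positive and superharmonic where it is negative.

(c) $U-Q_{-L}$ and $Q_L-U$ are subharmonic in $\mathbb C_+$.

**Lemma 4.1.** *There is exactly one function satisfying (a)–(c). It equals $\operatorname{Im}(xz+tz^2)+G\mu$, where $\mu$ is the image under $\zeta$ of $h\,m$ and $h$ is any maximizer in (1.5). Moreover, $\Phi\in C^1$ and*
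$$\Phi_x=-2\int\operatorname{Im}w\,d\mu,\qquad\Phi_t=-2\int\operatorname{Im}w^2\,d\mu. \tag{4.2}$$

**Proof.** Let $U,\tilde U$ satisfy (a)–(c), and suppose $U>\tilde U$ at $z_0\in\mathbb C_+$. We claim that $U-\tilde U$ is subharmonic near $z_0$. The map $y\mapsto Q_y(z_0)$ is continuous and nondecreasing, so one of three cases occurs at $z_0$.

- $\tilde U<Q_y<U$ for some $y$. Apply (b) to both functions.
- $\tilde U<Q_{-L}$. Apply (b) to $\tilde U$ and (c) to $U$.
- $U>Q_L$. Apply (b) to $U$ and (c) to $\tilde U$.

This proves the claim. By (a) and the maximum principle, $U\le\tilde U$. Uniqueness follows.

By (4.1) and the Schur test, the kernel $g(\zeta,\zeta')$ defines a bounded nonnegative operator on $L^2(m)$. So the maximum in (1.5) is attained. All maximizers have the same $\mu$, by strict convexity of $I$. Thus $\Phi$ is a maximum of affine functions over a weakly compact set, and the maximizing slope is unique. This gives $\Phi\in C^1$ and (4.2).

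Put $U=\operatorname{Im}(xz+tz^2)+G\mu$. Since $0\le\mu\le m_{-L}$, condition (c) holds. The two functions in (c) have a continuous sum, and $0\le G\mu\le2L\operatorname{Im}z$. This gives (a).

The first variation of (1.5) shows that, almost everywhere, $h=1$ where $Q_y(\zeta)>U(\zeta)$ and $h=0$ where $Q_y(\zeta)<U(\zeta)$. On the open set $\{U>Q_y\}$ we have $U>Q_s$ for all $s\le y$. Therefore $\mu\le m_y$ there, and
$$\Delta(U-Q_y)=2\pi(m_y-\mu)\ge0.$$
In the same way $\mu\ge m_y$ on $\{U<Q_y\}$. This is (b). ∎

**Proof of Theorem 1.2.** Let $|x|+c|t|\le L$. For any subsequential limit put
$$U=U_B-U_{(L,0)}+L\operatorname{Im}z.$$
Then $U-Q_y=U_B-U_{(y,0)}$. By Lemma 3.3 and (2.7), $U$ satisfies (a)–(c).

So all subsequential limits coincide, and $\Omega^\varepsilon$ converges along the whole family. Expanding $G\mu$ at infinity and using (4.2), we get
$$\Omega(B,z)-\Omega((L,0),z)+Lz=xz+tz^2+\frac{\Phi_x}z+\frac{\Phi_t}{2z^2}+O(z^{-3}).$$
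Differentiate in $x$ and compare with (2.7). Since $Dp^\varepsilon\to0$ weakly, we obtain $\frac23p^\varepsilon\to\Phi_{xx}$ and $-\frac13q^\varepsilon\to\frac12\Phi_{xt}$ in the sense of distributions, for each $t$. Boundedness turns this into weak-$*$ convergence. ∎

**Proof of Theorem 1.3.** The Riemann invariants of $(p,q)$ are constant along characteristics, so $r_-\le0\le r_+$ for all $t\in[0,T]$. Let $\xi(x,t,z)$ be the inverse conformal map built from $(p,q)(x,t)$. The dispersionless equations give $\xi_t=(\xi^2-\frac43p)_x$. Hence the form
$$\theta=\operatorname{Im}\xi\,dx+\operatorname{Im}\xi^2\,dt=\operatorname{Im}\xi\,(dx+2\operatorname{Re}\xi\,dt)$$
is closed. It is continuous in $z$, harmonic off the slits, and zero on them. Put $\tilde U_B=\int_0^B\theta$.

We show that $\tilde U_B-U_{(L,0)}+L\operatorname{Im}z$ satisfies (a)–(c) for large $L$. Condition (a) is clear. On a segment with $dx\ge C|dt|$ and $C$ large, the integrand is nonnegative for $|z|<2R$, and so it is subharmonic. This gives (c).

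To check (b), fix $z_0\in\Gamma$. Let $\varrho$ be the length of the slit on the ray through $z_0$. It is constant along one family of characteristics. The integral of $\theta$ along a path has three properties:

- it vanishes at $z_0$ if $\varrho\ge|z_0|$ on the path;
- it is harmonic near $z_0$ if $\varrho<|z_0|$ on the path;
- it is nonnegative and subharmonic if the path is horizontal and directed to the right.

Let $B$ lie on the characteristic issuing from $(y_0,0)$, and suppose that $\tilde U_B>U_{(y,0)}$ at $z_0$.

If $y\le y_0$, then $\varrho(s,0)<|z_0|$ for some $s\in[y,y_0]$, since otherwise the two values would be equal. Go from $(y,0)$ to $(s,0)$, then along the characteristic, then horizontally to $B$. Each part contributes a function subharmonic near $z_0$.

If $y>y_0$, then $\varrho(s,0)<|z_0|$ for all $s\in[y_0,y]$. Otherwise the characteristic from such an $s$ would give $\tilde U_B\le U_{(s,0)}\le U_{(y,0)}$ at $z_0$. So $\tilde U_B-U_{(y,0)}$ is harmonic near $z_0$.

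The opposite sign is symmetric, and (b) follows.

By Lemma 4.1, $\tilde U_B=U_B$. Thus $\Omega_x=\xi$ and $\Omega_t=\xi^2-\frac43p$. In particular $\xi^\varepsilon\to\xi$ and $p^\varepsilon\to p$ weakly. Passing to the limit in the second equation of (2.6), we get
$$(\xi^\varepsilon-\xi)^2\to0\quad\text{weakly on }\mathbb T\times(0,T).$$
Write $\xi^\varepsilon-\xi=\sum_{k\ge1}\delta_kz^{-k}$. The coefficient of $z^{-2}$ is $\delta_1^2=\frac49(p^\varepsilon-p)^2$, so $p^\varepsilon\to p$ in $L^2$. As in Lemma 3.2, it follows that $Dp^\varepsilon\to0$ in $L^2$. The coefficient of $z^{-4}$ is $2\delta_1\delta_3+\delta_2^2$, where $\delta_2=-\frac13(q^\varepsilon-q+Dp^\varepsilon)$. Hence $q^\varepsilon\to q$ in $L^2$. ∎

## 5. Finite-gap solutions. Proof of Theorem 1.1

Let $E_1,\dots,E_N$ be disjoint nondegenerate closed segments of the two open rays. Let $E$ be their union and $E^*$ its mirror image. The Schottky double $\mathcal X$ of $\mathbb C_+\setminus E$ has genus $N$. The function $\lambda=z^3$ is real on the boundary of this domain, so it is meromorphic on $\mathcal X$, with a single triple pole at $\infty$. Its finite critical points are $0$ and the ends of the $E_j$. Thus all its critical values are real.

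Let $\sigma_j$ be the signed measure on $E$ such that $\sigma_j(E_k)=\delta_{jk}$ and $G\sigma_j$ equals a constant $\Lambda_{jk}$ on each $E_k$. The matrix $\Lambda$ is positive definite. For $l=1,2$ let $\Omega_l=z^l+O(1/z)$ be holomorphic off $E\cup E^*$, real on $\mathbb R$, and have constant imaginary part on each $E_j$. This constant is $c_{lj}=\int\operatorname{Im}w^l\,d\sigma_j$. Put
$$a_j(z)=\int\log\frac{z-w}{z-\bar w}\,d\sigma_j(w),\qquad\Theta(v)=\sum_{n\in\mathbb Z^N}e^{-\langle\Lambda n,n\rangle+\langle n,v\rangle}.$$
The $a_j$ and $\Omega_l$ are the normalized abelian integrals of the first and second kind on $\mathcal X$, and $\Theta$ is its theta function. For $d\in\mathbb R^N$ define
$$\psi=e^{i(x\Omega_1+t\Omega_2)/\varepsilon}\chi,\qquad\chi=\frac{\Theta(v+a(z))}{\Theta(v)},\qquad v=2d-\frac2\varepsilon(xc_1+tc_2). \tag{5.1}$$

Up to a factor independent of $(x,t)$, this is the Baker–Akhiezer function. Since $\Theta(v)>0$, Krichever's theorem [Kr] shows that $\psi$ satisfies (1.1) for a smooth solution of (1.2) on $\mathbb R^2$. Expansion at infinity shows that $p$ and $q$ differ by real constants from $\frac32\varepsilon^2\partial_x^2\log\Theta(v)$ and $-\frac32\varepsilon^2\partial_x\partial_t\log\Theta(v)$. So this solution is real and bounded; compare [DN].

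**Lemma 5.1.** *Suppose that $c_1=\varepsilon\Lambda\mathbf 1$, where $\mathbf 1=(1,\dots,1)$, and that $E\subset\{|z|\le R_0\}$. Then the solution is $1$-periodic in $x$ and admissible, and*
$$|p|\le\tfrac32R_0^2,\qquad|q|\le\tfrac32R_0^3.$$

**Proof.** The shift $x\to x+1$ changes $v$ by $-2\Lambda\mathbf 1$. So it multiplies $\psi$ by $e^{ik}$, where $\varepsilon k=\Omega_1+i\varepsilon\sum a_j$. This proves periodicity. Note that $\operatorname{Im}k$ vanishes on $\mathbb R\cup E$ and is positive in $\mathbb C_+\setminus E$.

Fix $(x,t)$. The functions $D^l\psi$ are holomorphic sections of one line bundle over $\mathcal X\setminus\{\infty\}$. Consider sections whose quotient by the exponential in (5.1) has at most a pole at $\infty$. Since $\Theta(v)\ne0$, such a section vanishes if this quotient is $O(1/z)$. Hence all such sections are spanned over $\mathbb C[\lambda]$ by $\psi,D\psi,D^2\psi$. By the Riemann–Roch theorem they take arbitrary values at three distinct points.

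So the three Floquet solutions over any noncritical $\lambda$ are linearly independent. They are locally holomorphic in $\lambda$, which proves admissibility.

Put $F(z)=3z^2\Pi_{13}(z)$. It is holomorphic off $E\cup E^*$, since isolated singularities are removable by Lemma 2.2 i). By (2.5), $F\ge0$ on $\mathbb R$. Also by (2.5), $F\,dz=\varepsilon|\phi|^2dk$ is positive along the positively oriented boundary of $\mathbb C_+\setminus E$ around each $E_j$. Cauchy's formula gives a measure $\nu\ge0$ on $E$ such that
$$F(z)=1+i\int\Big(\frac1{z-w}-\frac1{z-\bar w}\Big)d\nu(w).$$
The inequality $F(0)\ge0$ reads $2\int|w|^{-2}\operatorname{Im}w\,d\nu\le1$.

For real $z$ we have $\Pi_{13}=|\psi|^2/Y^*JY$, so (2.7) gives $F=1-\frac{2p}{3z^2}+\frac{2q}{3z^3}+\dots$. Therefore
$$p=3\int\operatorname{Im}w\,d\nu,\qquad q=-3\int\operatorname{Im}w^2\,d\nu.$$
Since $|\operatorname{Im}w^2|=|w|\operatorname{Im}w$ on the rays, the bounds follow. ∎

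**Lemma 5.2.** *Let (1.4) hold with $\lambda_0=0$. Then there is a bounded family of admissible solutions satisfying (3.1). Its bound depends only on $\|p_0\|_\infty$.*

**Proof.** Fix a small $\delta>0$ and put
$$\nu'_y=(1-\delta)\,\nu_y|_{\{|z|\ge\delta\}},\qquad\gamma'(y,z)=\operatorname{Im}z-G\nu_y'(z)\ge\delta\operatorname{Im}z,\qquad m'_x=\int_x^1\nu'_y\,dy.$$
We construct a family, with a bound independent of $\delta$, such that
$$\operatorname{Im}\Omega^\varepsilon((x,0),z)\to\int_0^x\gamma'(y,z)\,dy\qquad\text{for }x\in[0,1]\text{ and large }z\in\mathbb C_+. \tag{5.2}$$
The $\Omega^\varepsilon$ form a normal family and $\xi^\varepsilon$ is periodic. So (3.1) will follow by letting $\delta\to0$ slowly. If $m_0'=0$, the zero solution satisfies (5.2), so assume $m_0'\ne0$.

*Step 1: the centres.* On each ray choose successive points $w_j$ such that the segment between neighbours has $m'_0$-measure $\varepsilon$. Their number is $N=O(1/\varepsilon)$. Attach labels $y_j\in(0,1)$ so that $\varepsilon\sum\delta_{(y_j,w_j)}\to\nu'_y\,dy$ weakly. To do this, cut the rays into short segments, distribute the labels in each according to the conditional law, and let the segments shrink slowly.

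A monic cubic takes values in an interval of length $r$ on a set of measure $O(r^{1/3})$. So a segment of length $r$ has $m_0'$-measure $O(r^{1/3})$, and $|w_j-w_k|\ge c\varepsilon^3$.

For small $r$, the sum $\varepsilon\sum\log|w_j-w_k|^{-1}$ over $0<|w_k-w_j|<r$ is at most the corresponding integral against $m_0'$, by monotonicity. That integral is $O(r^{1/4})$. Therefore, uniformly in $j$ and $x\in[0,1]$,
$$\varepsilon\sum_{k\ne j,\ y_k>x}g(w_j,w_k)=Gm_x'(w_j)+o(1). \tag{5.3}$$

*Step 2: the slits.* Let $E_j$ have centre $w_j$ and length $e^{-s_j/\varepsilon}$, where the $s_j$ range over a fixed compact interval in $(0,\infty)$.

Suppose a signed measure $\beta$ on $E$ has zero charge on each $E_k$. Let $\phi$ be a function whose gradient near $E$ is bounded by a power of $1/\varepsilon$. Then
$$\Big|\int\phi\,d\beta\Big|\le e^{-c/\varepsilon}I(\beta)^{1/2}.$$
To see this, subtract $\phi(w_k)$ near $E_k$ and cut off at the scale $|E_k|$. The resulting function has exponentially small Dirichlet integral.

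The potential of the arcsine probability measure $\sigma^0_j$ of $E_j$ agrees on $E$ with such a function $\phi$. Since $\sigma_j$ is orthogonal in energy to all such $\beta$, the difference $\sigma_j-\sigma_j^0$ has exponentially small energy. The same holds for the measure $\beta$ defined by $\operatorname{Im}\Omega_1=\operatorname{Im}z-G\beta$. Consequently
$$\Lambda_{jj}=s_j/\varepsilon+O(1),$$
and, up to exponentially small errors,
$$\Lambda_{jk}=g(w_j,w_k)\ \ (j\ne k),\qquad c_{1j}=\operatorname{Im}w_j,\qquad \Omega_1(z)=z,\qquad\operatorname{Re}a_j(z)=\log\Big|\frac{z-w_j}{z-\bar w_j}\Big|.$$
The last two formulas hold for $|z|\ge R_1$, where $R_1$ is fixed and large.

By (5.3), the periodicity condition $c_1=\varepsilon\Lambda\mathbf 1$ takes the form
$$s_j=\int_0^1\gamma'(y,w_j)\,dy+o(1). \tag{5.4}$$
Here $o(1)$ is continuous in $s$ and uniform. The integrals lie in a fixed compact subset of $(0,\infty)$. So Brouwer's theorem gives a solution $s$. By Lemma 5.1 we obtain a bounded admissible family for any choice of $d$.

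*Step 3: the phases.* Put $Q'_x=x\operatorname{Im}z+Gm'_x$, so that $Q_y'-Q_x'=\int_x^y\gamma'$. Choose
$$\varepsilon d_j=Q'_{y_j}(w_j)+\tfrac12s_j.$$
Let $t=0$ and $x\in[0,1]$. Define $n^x_j=1$ if $y_j>x$, and $n_j^x=0$ otherwise. By (5.3),
$$b_j:=\varepsilon\big(\tfrac12v-\Lambda n^x\big)_j=\int_x^{y_j}\gamma'(y,w_j)\,dy+\big(\tfrac12-n^x_j\big)s_j+o(1).$$
Hence $2|b_j|\le s_j+o(1)$ by (5.4).

Let $\hat\sigma_j$ be the uniform probability measure on the circle $|w-w_j|=\varepsilon^4$. The mutual energies of these measures are $g(w_j,w_k)$, and their own energies are $O(\log\frac1\varepsilon)$. For $l\in\mathbb Z^N$ put $\mathcal I(l)=I(\sum l_j\hat\sigma_j)+|l|^2$. Then, for some $\eta\to0$,
$$\langle\Lambda l,l\rangle-\frac2\varepsilon\langle l,b\rangle\ \ge\ \mathcal I(l)+\frac1\varepsilon\sum_j\big((s_j-\eta)l_j^2-(s_j+\eta)|l_j|\big)\ \ge\ \mathcal I(l)-\frac{2\eta N}\varepsilon.$$
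The left side is the logarithm of the ratio of the terms $n^x$ and $n^x+l$ of $\Theta(v)$. Regard the terms divided by $\Theta(v)$ as probabilities. Then $n^x+l$ has probability at most $\exp(-\mathcal I(l)+o(\varepsilon^{-2}))$.

*Step 4: the asymptotics.* For $|z|\ge R_1$, the function $w\mapsto\log|(z-w)/(z-\bar w)|$ is harmonic near the slits and vanishes on $\mathbb R$. After a cut-off it has bounded Dirichlet integral, so $|\langle l,\operatorname{Re}a(z)\rangle|\le C\,\mathcal I(l)^{1/2}$. Thus
$$|\chi(z)|\le e^{\langle n^x,\operatorname{Re}a(z)\rangle}\,\mathbb E\,e^{C\sqrt{\mathcal I(l)}}.$$
Fix $\vartheta>0$. Since $\sum_le^{-\mathcal I(l)/2}\le C^N$, the terms with $\mathcal I(l)>\vartheta\varepsilon^{-2}$ contribute $o(1)$ to the expectation. The others contribute at most $e^{C\sqrt\vartheta/\varepsilon}$. Hence, uniformly in $|z|\ge R_1$,
$$\varepsilon\log|\chi(z)|\le\int\log\Big|\frac{z-w}{z-\bar w}\Big|\,dm'_x(w)+o(1).$$
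The left side is subharmonic and the integral is harmonic in $|z|>R_1$, including $\infty$. Both vanish at $\infty$. By the mean value inequality, the left side converges to the integral in $L^1$ on circles. Thus $-\varepsilon\log|\psi(x,0,z)|\to Q'_x(z)$ for $z\in\mathbb C_+$, and (5.2) follows. ∎

**Proof of Theorem 1.1.** Lemma 3.2 gives i) ⇒ ii).

Conversely, let (1.4) hold with $\lambda_0=0$. Suppose first that $p_0,q_0$ are smooth and $p_0>0$. The dispersionless system is then strictly hyperbolic, so it has a smooth solution $(p,q)$ with $p>0$ on some interval $[0,T]$.

Take the family of Lemma 5.2. The proof of Theorem 1.3 used only (3.1), so this family converges to $(p,q)$ in $L^2(\mathbb T\times(0,T))$. By Fubini's theorem there are $t_\varepsilon\to0$ such that $(p^\varepsilon,q^\varepsilon)(\cdot,t_\varepsilon)\to(p_0,q_0)$ in $L^1(\mathbb T)$. The solutions shifted in time by $t_\varepsilon$ are admissible and satisfy (1.3).

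In the general case replace $r_\pm$ by $r_\pm*\omega_\delta\pm\delta$, where $\omega_\delta$ is a nonnegative mollifier. The new data are smooth, have $p_0>0$ and satisfy (1.4). They are uniformly bounded and tend to $(p_0,q_0)$ in $L^1$ as $\delta\to0$. The bound in Lemma 5.2 is uniform in $\delta$, so a diagonal choice completes the proof. ∎
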